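\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\IR}{\mathbb R}\newcommand{\IZ}{\mathbb Z}\newcommand{\IC}{\mathbb C}
\newcommand{\CD}{\mathcal D}\newcommand{\CZ}{\mathcal Z}\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}\newcommand{\CR}{\mathcal R}\newcommand{\CX}{\mathcal X}
\newcommand{\eps}{\varepsilon}\newcommand{\id}{\operatorname{id}}\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\op}{\mathrm{op}}\newcommand{\cstar}{\ensuremath{\mathrm C^*}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theoreme}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}\newtheorem*{defie}{Definition}

\title{Flows on finite strongly self-absorbing \cstar-algebras and their KMS states}
\author{Claude}
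\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\CD$ be a finite strongly self-absorbing \cstar-algebra, such as the Jiang--Su algebra or the CAR algebra. We consider flows on $\CD$ that are strongly outer, equivariantly $\CZ$-stable, of type $\mathrm{III}_1$, and have simple crossed product. We prove that the bundle of KMS states is a complete invariant for strong cocycle conjugacy of such flows, and that every compact simplex bundle with one point over $0$ occurs. The semi-strongly self-absorbing flows in this class correspond to the compact subsets of $\IR$ containing $0$, with tensor products corresponding to intersections. The UCT is not assumed.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Szab\'o developed the theory of strongly self-absorbing actions in \cite{Sz1,Sz2,Sz3} for all second-countable, locally compact groups. Its main application in \cite{Sz3} is an analog of Ocneanu's theorem: a countable torsion-free abelian group has only one strongly outer action on a strongly self-absorbing \cstar-algebra in the UCT class. The extension to torsion-free amenable groups, conjectured there, has since been obtained in \cite{GS2} for infinite algebras and in \cite{Cl} for finite ones. For compact groups, see \cite{IO}.

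This paper treats the group $\IR$. As for torsion-free discrete groups, $K$-theory presents no obstruction to uniqueness, because $KK^\IR=KK$. Uniqueness nevertheless fails on a large scale. Elliott, Sato and Thomsen \cite{EST} showed that the KMS states of a flow on the Jiang--Su algebra $\CZ$ can form any compact simplex bundle with one point over the inverse temperature $0$. We prove that, under the following hypotheses, this bundle is the only obstruction.

\begin{defie}
A flow $\alpha$ on a separable, unital, simple, nuclear \cstar-algebra $A$ with a unique tracial state $\tau$ is called \emph{regular} if
\begin{enumerate}
\item[(R1)] $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\CZ$;
\item[(R2)] $\alpha_t$ is outer on $\pi_\tau(A)''$ for all $t\ne0$;
\item[(R3)] $A\rtimes_\alpha\IR$ is simple;
\item[(R4)] $\alpha$ is of type $\mathrm{III}_1$, meaning that the dual flow fixes every extremal ray of traces on $A\rtimes_\alpha\IR$.
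\end{enumerate}
\end{defie}

Conditions (R1) and (R2) correspond to the hypotheses in the discrete case, and (R3) is the \cstar-algebraic form of full Connes spectrum. Condition (R4) says that the analog of the flow of weights is trivial.

\begin{theoreme}
Let $\CD$ be a finite strongly self-absorbing \cstar-algebra.
\begin{enumerate}
\item[(i)] Two regular flows on $\CD$ are strongly cocycle conjugate if and only if their KMS bundles are isomorphic.
\item[(ii)] Every compact simplex bundle with exactly one point over $0$ is the KMS bundle of a regular flow on $\CD$.
\item[(iii)] A regular flow on $\CD$ is semi-strongly self-absorbing if and only if it has at most one KMS state at each inverse temperature. For every compact set $K\subset\IR$ containing $0$ there is, up to very strong cocycle conjugacy, exactly one such flow $\gamma^K$ whose set of inverse temperatures is $K$. Moreover $\gamma^K\otimes\gamma^L\simeq\gamma^{K\cap L}$.
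\end{enumerate}
\end{theoreme}

For an arbitrary flow $\alpha$ on $\CD$, the flow $\alpha\otimes\gamma^K$ is regular, and its KMS bundle is the part of the bundle of $\alpha$ over $K$; see \ref{models}. So the theorem also classifies all flows on $\CD$ after stabilization by $\gamma^K$.

The closest earlier result is Szab\'o's classification of Rokhlin flows \cite{SzR}. Such flows have no KMS states at non-zero inverse temperature, and they do not exist on $\CZ$ or on UHF algebras. For flows with KMS states, Neagu \cite{Ne} proved that a generic quasi-free flow on $\mathcal O_2$ is determined among these by its inverse temperature. For von Neumann algebras, the corresponding results are the uniqueness of the injective $\mathrm{III}_1$ factor \cite{Ha} and the recent theorem of Houdayer and Marrakchi \cite{HM} on flows on the hyperfinite $\mathrm{II}_1$ factor. Both enter our proof, at inverse temperatures $\beta\neq0$ and $\beta=0$ respectively.

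The proof follows the trace-kernel strategy of \cite{Sch,CGSTW}, with KMS states in place of traces. Sections 2 and 3 show that KMS states govern the comparison of almost invariant elements. This takes the place of property (SI) of Matui and Sato \cite{MS}, and it relies on the resonance phenomenon discovered in \cite{HM}. Section 4 classifies equivariant maps modulo the kernel of the KMS states. Section 5 classifies their lifts, using random matrices as in \cite{HT1} and the stable uniqueness theorem of Gabe and Szab\'o \cite{GS1}. Section 6 contains the proof of the theorem.

\section{Preliminaries}

\begin{nota}
The following conventions apply throughout.
\begin{itemize}
\item Unless stated otherwise, $A$ and $B$ are separable, unital, simple, nuclear \cstar-algebras with flows $\alpha$ and $\gamma$. A flow is \emph{outer} if $\alpha_t$ is outer for all $t\neq0$. We write $\lambda_t=e^{itH}$ for the canonical unitaries of a crossed product and $\theta$ for the dual flow.
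\item We put $\alpha_f(x)=\int f(t)\alpha_t(x)\,dt$. For an open set $I\subset\IR$, the space $A(I)$ consists of the elements whose Arveson spectrum is a compact subset of $I$. Here $\alpha_t(x)=e^{ipt}x$ corresponds to spectrum $\{p\}$. Elements of $A(\IR)$ are called \emph{band-limited}. The same notation is used for a flow on a von Neumann algebra $M$, whose norm-continuous part is denoted by $M_c$.
\item A \emph{family} $x$ is a finite tuple, and sums such as $\sum x^*ax$ run over its members. Integrals over a parameter are treated as limits of such sums.
\item $B_{\infty,\gamma}$ is the continuous part of the sequence algebra. A \emph{diagonal argument} is the usual passage from approximate to exact solutions of countably many conditions in a sequence algebra or an ultraproduct.
\item (Very) strong cocycle conjugacy and semi-strong self-absorption are as in \cite[Section 1]{Sz3}. In particular, a strong cocycle conjugacy is one whose cocycle is a locally uniform limit of coboundaries.
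\end{itemize}
\end{nota}

\begin{defi}[see \cite{BEK,EST}]
A \emph{$\beta$-KMS state} is an invariant state $\omega$ with $\omega(xy)=\omega(y\alpha_{i\beta}(x))$ for band-limited $x,y$. The \emph{KMS bundle} $S(\alpha)$ is the space of all such pairs $(\omega,\beta)$, fibred over $\IR$. We usually suppress $\beta$, and we call $\omega$ \emph{extremal} if it is extreme in its fibre. We write $M_\omega=\pi_\omega(A)''$ and $\|x\|_\omega=\omega(x^*x)^{1/2}$.

A \emph{compact simplex bundle} is a compact metrizable space $S$ with a continuous map $\pi:S\to\IR$ whose fibres are Choquet simplices, such that the space $\operatorname{Aff}(S)$ of continuous, fibrewise affine functions separates points. Morphisms are continuous, fibrewise affine maps over $\IR$.
\end{defi}

\begin{rem}\label{dual}
The densely defined, lower semicontinuous traces on $A\rtimes\IR$ form a lattice cone. Those scaled by $\theta$ are the multiples of the dual traces $\hat\omega$ of KMS states, given by
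\[
\hat\omega(af(H))=\omega(a)\int f(p)e^{-\beta p}\,dp ,
\]
and $\hat\omega$ generates $M_\omega\rtimes\IR$; see \cite{KK,Th}.

Let $\alpha$ be regular. By (R4), every extremal trace is a multiple of some $\hat\omega$. Conversely, let $\omega$ be extremal. The decomposition of $\hat\omega$ into extremal traces is unique, so almost all of its components are scaled at the same rate as $\hat\omega$. Hence $\hat\omega$ is extremal and $M_\omega\rtimes\IR$ is a factor. If $\beta\ne0$, this means that $M_\omega$ is of type $\mathrm{III}_1$.
\end{rem}

Let $(\CR_\beta,\nu,\omega_\beta)$ be the $\mathrm W^*$-algebraic infinite tensor power of $M_3$, with the flow generated by $\operatorname{diag}(0,1,\sqrt2)$ and its Gibbs state at $\beta$.

\begin{theorem}\label{Wstar}
Let $\alpha$ be regular, $(\omega,\beta)\in S(\alpha)$ and $\eps>0$. Let $Z$ be the center of $M_\omega$. Then $M_\omega$ can be identified with $Z\bar\otimes\CR_\beta$ so that $\|\omega-\omega|_Z\otimes\omega_\beta\|<\eps$ and $\alpha_t=\ad(u_t)\circ(\id\otimes\nu_t)$, where the $u_t$ are unitaries with $\|u_t-1\|_\omega<\eps$ for $|t|\le1/\eps$.
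\end{theorem}
\begin{proof}
For $\beta\ne0$, use the uniqueness of the injective $\mathrm{III}_1$ factor \cite{Co,Ha} and the approximate unitary equivalence of its normal states \cite{CS}. The $u_t$ are given by the Connes cocycle, which tends to $1$ as the two states approach each other.

For $\beta=0$, we have two outer flows with full Connes spectrum on the hyperfinite $\mathrm{II}_1$ factor. They have the Rokhlin property by \cite{HM}. By \cite{MT} they are cocycle conjugate via an approximate coboundary.
\end{proof}

Let $M$ be a von Neumann algebra with separable predual and a flow. A \emph{covariant $A$-$M$-bimodule} is a Hilbert space bimodule, normal for $M$, with a unitary group $U$ implementing both flows. It is a representation of $(A\otimes M_c^{\op})\rtimes\IR$. Likewise a covariant $M$-$M$-bimodule is a representation of $(M_c\otimes_{\max}M_c^{\op})\rtimes\IR$. The symbol $\prec$ denotes weak containment of these representations.

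\begin{lemma}\label{seq}
We have $\CH\prec\CK$ if and only if every $\xi\in\CH$ admits a sequence of vectors $\xi_n$ in finite multiples of $\CK$ with $\langle a(U_t\xi_n)b,\xi_n\rangle\to\langle a(U_t\xi)b,\xi\rangle$ for all $a,b,t$.
\end{lemma}
\begin{proof}
Sufficiency follows from dominated convergence. Conversely, Fell's theorem gives a net for which the coefficients converge locally uniformly in $t$ whenever $a,b$ are norm-continuous. This net is asymptotically equicontinuous under $U$, so the functionals it induces on each copy of $M$ converge weakly. By convexity we may make them converge in norm. Pass to a sequence using countable dense sets. The norm convergence extends the conclusion to all $a,b$.
\end{proof}

Let $J$ be a separable \cstar-algebra with a flow. A \emph{covariant pair} for $A$ on a countably generated Hilbert $J$-module $X$ consists of a representation of $A$, possibly non-unital, and a compatible flow $V$ on $X$. If the representation is unital, we call $X$ a \emph{correspondence}. A \emph{Cuntz pair} consists of two covariant pairs $(\varphi,V)$ and $(\psi,V')$ on $X$ such that $\varphi(a)-\psi(a)$ and $V_tV'_{-t}-1$ are compact.

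\begin{theorem}\label{KKfacts}
The following hold, also for $A=\IC$.
\begin{enumerate}
\item[(i)] The forgetful map $KK^\IR_*(A,J)\to KK_*(A,J)$ is bijective \cite[Section 5]{Ka}.
\item[(ii)] A Kasparov cycle with trivial class becomes operator homotopic to a degenerate cycle after adding a degenerate cycle \cite[5.11]{BS}.
\item[(iii)] Every class in $KK^\IR(A,J)$ is given by a Cuntz pair. Suppose that a Cuntz pair has trivial class. If $V\ne V'$, first add a suitable Cuntz pair with zero representations. Then, after adding a suitable covariant pair to both sides, there are unitaries $w_n\in1+\mathbb K(X)$ with $w_n\varphi(a)w_n^*\to\psi(a)$ and $w_nV_tw_n^*V'_{-t}\to1$ in norm, locally uniformly in $t$ \cite{GS1}.
\end{enumerate}
\end{theorem}

\section{Flows on injective von Neumann algebras}

In this section, $M$ is an injective von Neumann algebra with separable predual, and $\alpha$ is a flow on $M$ that is ergodic on the center.

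Represent $N=M\rtimes\IR$ on $\CK=L^2(\IR,L^2(M))$. The dual flow is $\theta_p=\ad\mu_p$, where $\mu_p$ commutes with $M$ and $\lambda_t\mu_p\lambda_t^*=e^{ipt}\mu_p$. Put $P=M'\cap N$. For $g=(s,p)$ and $g'=(s',p')$ in $\IR^2$, put
\[
\delta_g=\ad(\lambda_s\mu_p)|_P,\qquad \langle g,g'\rangle=sp'+s'p .
\]
Then $\delta$ is an ergodic action of $\IR^2$. Let $\Sigma\subset\IR^2$ be its spectrum, where $g$ stands for the character $e^{-i\langle g,\cdot\rangle}$. The annihilator $\Sigma^\perp$ is the kernel of $\delta$. The next lemma is the resonance phenomenon of \cite{HM}, in the generality that we need.

\begin{lemma}\label{resonance}
The set $\Sigma$ is a group contained in $\Sigma^\perp$. It is a coordinate axis or it is discrete. In the discrete case, for each $g=(s,p)\in\Sigma$ there is a unitary $u_g\in M$ with $u_g^*\lambda_s\in P$, so that $\ad u_g=\alpha_s$ and $\alpha_t(u_g)=e^{ipt}u_g$.
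\end{lemma}
\begin{proof}
By ergodicity, the range projections of the elements of a non-zero spectral subspace have supremum $1$. So products of non-zero spectral subspaces are non-zero, and $\Sigma$ is a closed subgroup.

For $x\in P$ and $n\in N$, consider the functions $F(t,q)=\alpha_t(x)\theta_q(n)$ and $G(t,q)=\theta_q(n)\alpha_t(x)$. Expand them, as tempered distributions, in the characters $e^{-i(tp+qs)}$. If $n=m\lambda_s$ with $m\in M$, then $\theta_q(n)=e^{-iqs}n$ and $G(t,q)=F(t+s,q)$. Hence $\hat G=e^{-ips}\hat F$. By normality this identity holds for all $n\in N$.

Now let $x,y\in P$ and $\Phi(g_1,g_2)=\delta_{g_1}(x)\delta_{g_2}(y)$. Commuting the two factors twice gives $\hat\Phi=e^{-i\langle g,g'\rangle}\hat\Phi$, where $g,g'$ are the spectral variables. Suppose that $g,g'\in\Sigma$ and $\langle g,g'\rangle\notin2\pi\IZ$. Then the product of small spectral subspaces around $g$ and $g'$ vanishes, a contradiction. So $\Sigma\subset\Sigma^\perp$.

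If $\Sigma$ contains a line, it follows that this line is an axis and equals $\Sigma$. If $\Sigma$ is discrete, each $g\in\Sigma$ has an eigenvector $y$, which we may take unitary by ergodicity. Then $u_g=\lambda_sy^*$ is fixed by $\theta$, so it lies in $M$.
\end{proof}

For a covariant bimodule $\CH$, its \emph{twist} $\CH_g$ is obtained by composing the left action with $\alpha_{-s}$ and multiplying $U_t$ by $e^{ipt}$. Let $R=P'=M\vee N'\subset\mathbb B(\CK)$, with the flow $\ad\lambda$. Its standard form is a covariant $M$-$M$-bimodule.

\begin{lemma}\label{LR}
We have $L^2(R)\prec L^2(M)$, and $L^2(R)_g\cong L^2(R)$ for $g\in\Sigma^\perp$.
\end{lemma}
\begin{proof}
If $g\in\Sigma^\perp$, then $\lambda_s\mu_p\in R$. Left multiplication by this unitary gives the isomorphism.

The algebra $N'$ is injective, so it is generated by an increasing sequence of finite-dimensional subalgebras $F_k$. Put $R_k=M\vee F_k$. The flow is trivial on $F_k$ and ergodic on the center of $M$. Hence $R_k\cong M\otimes F_k$ equivariantly, and $L^2(R_k)$ is a multiple of $L^2(M)$.

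Embed $L^2(R_k)$ into $L^2(R)$ by means of a faithful normal state $\Phi$. For a faithful normal state $\Psi$, the relative modular operators of the restrictions to $R_k$ converge to $\Delta_{\Psi,\Phi}$ in the strong resolvent sense, by monotone convergence of forms; cf.\ \cite{Ar}. Comparing norms gives $(\Psi|_{R_k})^{1/2}x\to\Psi^{1/2}x$ for $x\in\bigcup_kR_k$. Taking for $\Psi$ the translates of $\Phi$, we see that the modular conjugations and the standard implementations of the flow converge strongly. Now apply \ref{seq}.
\end{proof}

\begin{prop}\label{faithful}
Suppose that $A\subset M$ is an invariant unital subalgebra on which $\alpha$ is outer, and that $A\rtimes\IR$ is simple. Then $E=(A\otimes M_c^{\op})\rtimes\IR$ acts faithfully on $L^2(M)$.
\end{prop}
\begin{proof}
By \ref{LR} it suffices to show that the kernel $I$ of $E$ on $L^2(R)$ is zero. Twisting defines an action of $\IR^2$ on $E$, and $I$ is invariant under $\Sigma^\perp$.

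We use the following observation. Let $A_1$ be a nuclear algebra without non-trivial invariant ideals, mapping unitally and equivariantly to $M$. An ideal of $(A_1\otimes M_c^{\op})\rtimes\IR$ that is invariant under all twists is induced from an $(\alpha\otimes\id)$-invariant ideal of the tensor product. If it is non-zero, the latter ideal contains a non-zero elementary tensor by Kirchberg's slice lemma, and hence a non-zero element $1\otimes b$. So it does not annihilate $L^2(R)$.

If $\Sigma$ is the $p$-axis, then $I$ is invariant under the dual flow. Since $A$ is simple, the same argument gives $I=0$.

If $\Sigma$ is the $s$-axis, then $I$ is invariant under $\alpha\otimes\id$. The crossed product of $E$ by this flow is $(A\rtimes\IR)\otimes(M_c^{\op}\rtimes\IR)$. Its first factor is simple and nuclear, so $I\rtimes\IR$ is invariant under $\theta\otimes\id$. Thus $I$ is invariant under all twists, and $I=0$.

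Let $\Sigma$ be discrete. The $u_g$ multiply up to scalars. Let $A_1=A\rtimes\Sigma$ be the corresponding twisted crossed product, with $\alpha_t(u_g)=e^{ipt}u_g$. Let $\Sigma_0$ be the intersection of $\Sigma$ with the $p$-axis. Then $A_1$ is a $C(\hat\Sigma_0)$-algebra. Its fibres are simple by outerness \cite{Ki}, and $\alpha$ permutes them transitively. So the observation applies to $E_1=(A_1\otimes M_c^{\op})\rtimes\IR$.

Let $u'_g$ denote right multiplication by $u_g^*$. The elements $z_g=(u_g\otimes u_g')^*\lambda_s$ form a group of central unitary multipliers of $E_1$, and the twist by $g'$ multiplies $z_g$ by $e^{i\langle g,g'\rangle}$. Thus $E_1$ is an equivariant $C(\IR^2/\Sigma^\perp)$-algebra. It is therefore induced from its fibre $F=E_1/(z_g-1)$; see \cite[3.53]{Wi}.

Each $z_g$ acts as $1$ on $L^2(R)$, because $u_g^*\lambda_s\in R'$. The kernel of $F$ on $L^2(R)$ is $\Sigma^\perp$-invariant. It induces an ideal of $E_1$ that is invariant under all twists and annihilates $L^2(R)$. So $F$ acts faithfully. Finally, the dual action of $\hat\Sigma$ on $A_1$ fixes $E\subset E_1$ and permutes the fibres of $E_1$ transitively. Hence $E\to F$ is injective.
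\end{proof}

\begin{lemma}\label{twist}
If $M$ is a factor, then $L^2(M)_g\prec L^2(M)$ for all $g\in\Sigma^\perp$.
\end{lemma}
\begin{proof}
We use that $L^2(Q)\prec L^2(R)$ as ordinary $Q$-$Q$-bimodules whenever $Q\subset R$ is injective; see \cite[Appendix]{BMO}. The $p$-axis does not occur as $\Sigma$, since in that case $P\subset N^\theta=M$ would be trivial.

If $\Sigma$ is the $s$-axis, then so is $\Sigma^\perp$, and $N\subset R$. Hence $L^2(N)\prec L^2(R)$. The flow is implemented by $\lambda_t\in N$, so by \ref{seq} this also holds covariantly. Now use $L^2(N)=\int^\oplus L^2(M)_{(s,0)}\,ds$ and \ref{LR}.

Let $\Sigma$ be discrete. By amenability of $\IR$, the ordinary weak containment gives $L^2(M)\prec\bigoplus_gL^2(R)_g$ covariantly. Since $L^2(M)$ is irreducible and $\IR^2/\Sigma^\perp$ is compact, there is $g_0$ with
\[
L^2(M)\prec L^2(R)_{g_0}\prec L^2(M)_{g_0}.
\]
Passing to conjugate bimodules replaces $g_0$ by $-g_0$ in the outer terms. Twisting back gives $L^2(M)_{g_0}\prec L^2(M)$. So $L^2(M)$ is weakly equivalent to $L^2(R)_{g_0}$, which is invariant under $\Sigma^\perp$.
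\end{proof}

The following device turns vectors into elements with prescribed spectrum.

\begin{rem}\label{smooth}
Suppose that finitely many normal functionals are to be evaluated only on elements with spectrum in a fixed compact set. We may then convolve them with a suitable Schwartz function. After that they are linear combinations of positive functionals dominated by a faithful normal state $\phi$ of the form $\int\phi_0\circ\alpha_t\,(1+t^2)^{-1}dt$. Such a state satisfies $\phi\circ\alpha_t\le2(1+t^2)\phi$.

Put $\Omega=\phi^{1/2}$, and let $\zeta=\rho^{1/2}$ for a positive functional $\rho\le\phi$. For fixed $s$ we can write
\[
U_{-t}\zeta=\Omega b_t=a_tU_s\Omega,\qquad a_t,b_t\in M,\quad \|a_t\|,\|b_t\|=O(1+|t|).
\]
For a Schwartz function $f$, the operators $S_f=\int f(t)U_tb_t^{\op}\,dt$ and $S'_f=\int f(t)U_ta_t\,dt$ satisfy
\[
\alpha_f(x)\zeta=S_f(x\Omega),\qquad\zeta\alpha_f(x)=S_f'((U_s\Omega)x)\qquad(x\in M).
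\]
The operator $S_f$ is defined on every covariant bimodule.
\end{rem}

\begin{defi}
For $x\in M$ let $T_x(m)=x^*mx$, where $m$ is band-limited. For $g=(s,p)$, let $\Gamma_g$ be the set of $(c,d)\in[0,\infty)^2$ with the following property. For every neighborhood $I$ of $p$, the pair $(c\alpha_{-s},d\alpha_s)$ lies in the point-ultraweak closure of the convex cone generated by the pairs $(T_x,T_{x^*})$ with $x\in M(I)$.
\end{defi}

Taking products and iterated limits shows that $\Gamma_g\Gamma_{g'}\subset\Gamma_{g+g'}$, with coordinatewise multiplication. Taking adjoints shows that $(c,d)\in\Gamma_g$ implies $(d,c)\in\Gamma_{-g}$.

\begin{prop}\label{Gamma}
If $M$ is a factor, then $\Gamma_g\ne\{0\}$ for all $g\in\Sigma^\perp$.
\end{prop}
\begin{proof}
By compactness of the segment $c+d=1$, it suffices to treat one $I$, finitely many $m$, and finitely many functionals $\rho$ as in \ref{smooth}, up to a given error. Choose a Schwartz function $f$ with $\alpha_f(M)\subset M(I)$ and $\int f(t)e^{ipt}dt=1$. Let $\Delta$ be the relative modular operator with $\Delta^{1/2}x\Omega=(U_s\Omega)x$. For $y=\alpha_f(x)$ and $\xi=x\Omega$ we have
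\begin{equation}\label{eq:cr}
\rho(y^*my)=\langle S_f^*mS_f\xi,\xi\rangle,\qquad
\rho(ymy^*)=\langle S_f'^*m^{\op}S'_f\Delta^{1/2}\xi,\Delta^{1/2}\xi\rangle .
\end{equation}

Let $\mathcal A$ consist of all integrals, over finite measures, of bounded Borel fields of operators of the form $aU_tb^{\op}$ on $L^2(M)$. This is a $*$-algebra containing the operators in \eqref{eq:cr}. It is invariant under $\ad\Delta^{it}$, because $\Delta^{it}U_r\Delta^{-it}$ differs from $U_r$ by a left and a right Connes cocycle.

By \ref{twist} and \ref{seq}, there is a sequence $\xi_n$ in multiples of $L^2(M)$ whose coefficients converge to those of $\Omega\in L^2(M)_g$. By dominated convergence, $\chi(T)=\lim\langle T\xi_n,\xi_n\rangle$ exists on $\mathcal A$, and it is the value of the same expression at $\Omega\in L^2(M)_g$. Three properties follow.
\begin{itemize}
\item The state $\chi$ is pure, since $M$ is a factor.
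\item It is invariant under $\ad\Delta^{it}$. Indeed, on $L^2(M)_g$ this automorphism is implemented by $\Delta_\phi^{it}$, which fixes $\Omega$.
\item Its values on the two operators in \eqref{eq:cr} are $\rho(\alpha_{-s}(m))$ and $\rho(\alpha_s(m))$. Indeed, on $L^2(M)_g$ we have $S_f\Omega=\zeta$ and $S_f'\Omega=U_{-s}\zeta$.
\end{itemize}

Let $k\in C_c^\infty(-\eps,\eps)$ have $L^2$-norm $1$, and put $\xi_{n,r}=k(\log\Delta-r)\xi_n$. By Plancherel's theorem, $\int\langle T\xi_{n,r},\xi_{n,r}\rangle\,dr$ is an average of $\langle\Delta^{it}T\Delta^{-it}\xi_n,\xi_n\rangle$ against a fixed probability density in $t$. So it converges to $\chi(T)$. Thus $\chi$ lies in the closed convex hull of the states given by unit vectors whose $\log\Delta$-spectrum is contained in some interval $[r-\eps,r+\eps]$. By Milman's theorem, $\chi$ is a limit of such states.

For such a vector $\xi$ we have $\|e^{-r/2}\Delta^{1/2}\xi-\xi\|=O(\eps)$. Approximate $\xi$ by $x\Omega$ in the graph norm of $\Delta^{1/2}$. By \eqref{eq:cr}, the pair $(T_y,e^{-r}T_{y^*})$ approximates $(\alpha_{-s},\alpha_s)$ on the given data. Now divide $y$ by $(1+e^r)^{1/2}$.
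\end{proof}

\section{Comparison by KMS states}

In this section, $\alpha$ is an outer flow on $A$ with simple crossed product. A \emph{completion} of $A$ is a von Neumann algebra $M$ as in Section 2 that contains $A$ equivariantly as a weakly dense subalgebra.

\begin{lemma}\label{HB}
Let $I$ be bounded and open. Let $Q(x_1,\dots,x_m)$ be a tuple of sums of expressions $x_i^*a\alpha_t(x_i)$ and $x_iax_i^*$, where the elements $a\in A$ are band-limited. Let $y$ be a tuple of scalars. Suppose that for every completion $M$, the tuple $y$ lies in the ultraweakly closed convex cone generated by $Q(M(I)^m)$. Then $y$ lies in the norm-closed convex cone generated by $Q(A(I)^m)$.
\end{lemma}
\begin{proof}
Otherwise there is a functional $\rho$ with $\operatorname{Re}\rho(y)>0$ and $\operatorname{Re}\rho\circ Q\le0$ on $A(I)^m$. All elements involved have spectrum in a fixed compact set. After smoothing, we may thus assume that $\rho$ is normal on the weak closure $M$ of $A$ in a separable covariant representation.

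By Kaplansky's theorem and smoothing, the inequality $\operatorname{Re}\rho\circ Q\le0$ extends to $M(I)^m$. This set is stable under multiplication by invariant central projections. Disintegrate over these projections. Almost every fibre is a completion, and on it the inequality holds for $A(I)^m$, hence for the weak closure. On a set of fibres of positive measure, $\operatorname{Re}\rho(y)>0$. This contradicts the hypothesis.
\end{proof}

\begin{prop}\label{columns}
Let $(\CH,U)$ be a covariant representation of $A$, and let $\xi\in\CH$ have spectrum in a bounded open set $I$. For every compact set $F\subset A$ and all $T,\eps>0$, there is a family $r$ in $A(I)$ with
\[
\Big\|\sum r^*a\alpha_t(r)-\langle aU_t\xi,\xi\rangle1\Big\|<\eps\qquad(a\in F,\ |t|\le T).
\]
\end{prop}
\begin{proof}
We may assume that $F$ is finite, band-limited and contains $1$. By Bernstein's inequality it suffices to treat finitely many $t$. By \ref{HB} we may work in a completion $M$, and test against functionals $\rho$ as in \ref{smooth}.

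Choose $f$ with $\alpha_f(M)\subset M(I)$ and $\int f(t)U_t\xi\,dt=\xi$. For $r=\alpha_f(x)$ we have
\[
\rho(r^*a\alpha_t(r))=\langle S_f^*aS_{f(\cdot-t)}x\Omega,x\Omega\rangle .
\]
On the bimodule $\CH\otimes L^2(M)$, the same operator has the value $\langle aU_t\xi,\xi\rangle\rho(1)$ at $\xi\otimes\Omega$. By \ref{faithful}, this bimodule is weakly contained in $L^2(M)$. The claim follows from \ref{seq}, dominated convergence and the density of $M\Omega$.
\end{proof}

\begin{rem}\label{matrix}
Given $\xi_1,\dots,\xi_m\in\CH$, there are likewise families $(r_{j,i})_i$ in $A$ such that $\sum_ir_{j,i}^*a\alpha_t(r_{l,i})$ approximates $\langle aU_t\xi_l,\xi_j\rangle1$. Indeed, by density we may assume that each $\xi_j$ is a finite sum of vectors $aU_t\xi$, with $\xi$ taken from finitely many band-limited vectors that generate orthogonal subrepresentations. Replace $aU_t\xi$ by $a\alpha_t(r)$, using disjoint index sets for different $\xi$.

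Multiplying $U$ by a character, we also find for each non-empty open set $I$ a family $r$ in $A(I)$ with $\sum r^*r$ arbitrarily close to $1$. Taking $I=\pm(1,2)$ in the KMS condition bounds $\beta$. Hence $S(\alpha)$ is compact.
\end{rem}

Call a completion $M$ \emph{infinite} if, for some bounded open set $I$, there is a net of families $w$ in $M(I)$ with $\sum w^*w\to1$ and $\sum ww^*\to0$ ultraweakly.

\begin{lemma}\label{dichotomy}
\begin{enumerate}
\item[(i)] In an infinite completion, $I$ can be taken to be any neighborhood of $0$.
\item[(ii)] If $\alpha$ is regular, then every completion is infinite or equals $M_\omega$ for an extremal KMS state $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be a Schwartz function with $2\pi\|f\|_2^2=1$ whose Fourier transform has small support around $0$. Put $x_p=\int e^{-ipt}f(t)\alpha_t(x)\,dt$. This element has spectrum near $p$, and
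\begin{equation}\label{eq:pl}
\int x_p^*x_p\,dp=\alpha_{2\pi|f|^2}(x^*x),\qquad\int x_px_p^*\,dp=\alpha_{2\pi|f|^2}(xx^*).
\end{equation}

(i) For $w\in M(I)$, only $p$ in a fixed compact set contribute to \eqref{eq:pl}. Multiply $w_p$ on the left by a family $r$ from \ref{matrix} with spectrum near $-p$ and $\sum r^*r\approx1$. Finitely many families $r$ suffice, independently of $w$. The products have spectrum near $0$. The limit of the first sum changes arbitrarily little, and the second sum still tends to $0$.

(ii) Suppose that $M$ is not infinite. We claim that one of the following holds:
\begin{enumerate}
\item[(a)] $(1,1)\in\Gamma_{(s,0)}$ for all $s$;
\item[(b)] there is $L$ such that every point $(0,p)$ lies within distance $L$ of some $g$ with $(1,1)\in\Gamma_g$.
\end{enumerate}
If $M$ is not a factor, the flow on its center is periodic or essentially free. Then (b) follows by using central eigenunitaries, or the approximate ones given by the Rokhlin lemma.

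Let $M$ be a factor. Since $M$ is not infinite, the ratios $c/d$ of the non-zero elements of $\Gamma_g$ are bounded away from $0$ and $\infty$, uniformly for $g$ in any strip $|p|\le L$. If $\Sigma$ lies in the $s$-axis, then $\Sigma^\perp$ contains this axis. Taking powers of the elements given by \ref{Gamma} then shows $c=d$, which is (a).

Otherwise $\Sigma$ is discrete and contains a point $g_0$ off the $s$-axis. The unitary $u_{g_0}$ shows that $(1,1)\in\Gamma_{\pm g_0}$. If $(c,d)\in\Gamma_g$, then $(c^k,d^k)\in\Gamma_{kg-jg_0}$ for all $k\geq1$ and $j\in\IZ$. Choosing $j$ so that $kg-jg_0$ stays in a fixed strip gives $c=d$. Since $\Sigma^\perp$ is cocompact, (b) follows from \ref{Gamma}.

\emph{Assume (b).} Suppose that $M$ is properly infinite. Choose a family $v$ with $\sum v^*v=1$ and $\sum vv^*\le1/n$. Multiply $v_p$ on the left by families witnessing $(1,1)\in\Gamma_g$, where $g=(s(p),p')$ is within distance $L$ of $(0,-p)$. The products have spectrum in a fixed bounded set. In the limit, their two sums are $1$ and
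\[
\sum\int\alpha_{s(p)}(v_pv_p^*)\,dp .
\]
Apply Sobolev's inequality on $[-L,L]$ to the function $s\mapsto e^{-ips}\alpha_s(v_p)$, and then \eqref{eq:pl} for $f$ and $f'$. This bounds the last expression by $C/n$, where $C$ depends only on $f$ and $L$. So $M$ is infinite, a contradiction. Hence $M$ is finite, and $M=M_\tau$.

\emph{Assume (a).} Let $e\in N$ be the spectral projection of $H$ for $(-1,1)$. Let $\mathsf E$ be the dual operator-valued weight from $N$ to $M$, so that $\mathsf E(e)=c1$ with $0<c<\infty$.

Suppose that $e$ is properly infinite. Choose $y_1,\dots,y_n\in eNe$ with $y_i^*y_i=e$ and $\sum y_iy_i^*\le e$. Let $k\in C_c^\infty(\IR)$ equal $1$ on $[-1,1]$. Approximate $y_i$ boundedly and $*$-strongly by elements $y\in k(H)C_c(\IR,A)k(H)$. Such an element has the form $y=\int\lambda_ty(t)\,dt$, where all $y(t)$ have spectrum in a bounded set depending only on $k$. Moreover
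\[
\mathsf E(y^*y)=\int y(t)^*y(t)\,dt,\qquad\mathsf E(yy^*)=\int\alpha_t(y(t)y(t)^*)\,dt .
\]
These converge to $c1$ and $\mathsf E(y_iy_i^*)$, since $\mathsf E(k(H)\cdot k(H))$ is bounded and normal. Multiply $y(t)$ on the left by families witnessing $(1,1)\in\Gamma_{(t,0)}$, collect over $i$, and divide by $\sqrt{nc}$. The two sums tend to $1$ and to an element of norm at most $1/n$. So $M$ is infinite, a contradiction.

Hence $N$ has a normal semifinite trace $\mathrm{Tr}$ with $0<\mathrm{Tr}(e)<\infty$. Its restriction to the simple algebra $A\rtimes\IR$ is non-zero and densely defined. By (R4), every trace on $A\rtimes\IR$ is quasi-equivalent to its translates under $\theta$. So $\theta$ fixes every central projection of $N$ under the support of $\mathrm{Tr}$. As $\theta$ is ergodic on the center, $N$ is a factor. Thus $\mathrm{Tr}$ restricts to a multiple of an extremal trace $\hat\omega$, and $M=M_\omega$.
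\end{proof}

We arrive at the comparison theorem.

\begin{theorem}\label{comparison}
Let $\alpha$ be regular. Let $h\in A$ be positive and band-limited, with $\omega(h)<\eta$ for all $\omega\in S(\alpha)$. For every $\eps>0$ there is a family $w$ in $A((-\eps,\eps))$ with
\[
\Big\|\sum w^*w-1\Big\|<\eps,\qquad\sum w^*hw\le\eta+\eps,\qquad\sum whw^*\le\eta+\eps .
\]
\end{theorem}
\begin{proof}
Apply \ref{HB} to
\[
Q(w,v_1,v_2)=(w^*w,\ w^*hw+v_1^*v_1,\ whw^*+v_2^*v_2),\qquad y=(1,\eta,\eta).
\]
It suffices to find, in each completion, families $w$ whose three sums tend to $1$ and to two scalars in $[0,\eta]$.

Suppose that the completion is infinite. Apply \ref{columns} to the GNS vector of $\tau$. This gives a family $r$ with spectrum near $0$ such that $\sum r^*r\approx1$ and $\sum r^*hr\approx\tau(h)$. Take the products $rw'$, with $w'$ as in \ref{dichotomy}(i). Their three sums approximate $1$, $\tau(h)$ and $0$.

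Otherwise the completion is $M_\omega$ with $\omega$ extremal. Identify it with $\CR_\beta$ as in \ref{Wstar}. Let $u_k$ be the self-adjoint unitary exchanging the first $k$ tensor factors with the next $k$. Then $u_khu_k\to\omega_\beta(h)$ ultraweakly. Since $u_k$ is fixed by $\nu$ and commutes with $\omega_\beta$, it is almost $\alpha$-invariant in $\|\cdot\|_\omega$. This holds uniformly in $k$, to a degree governed by the tolerance in \ref{Wstar}. So a self-adjoint smoothing $w=\alpha_f(u_k)$ with small spectrum is close to $u_k$ in $\|\cdot\|_\omega$. Its three sums approximate $1$, $\omega(h)$ and $\omega(h)$.
\end{proof}

\section{Classification modulo the KMS kernel}

Let $\gamma$ be a regular flow on $B$. Put $C=B_{\infty,\gamma}$ and
\[
J=\Big\{(x_n)\in C:\ \sup_{\omega\in S(\gamma)}\|x_n\|_\omega\to0\Big\}.
\]
The inverse temperatures are bounded, so the KMS condition shows that $J$ is stable under right multiplication by band-limited elements. Thus $J$ is a closed invariant ideal.

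By (R1) and \cite[3.7]{Sz1}, there are asymptotically multiplicative and asymptotically equivariant u.c.p.\ maps $\Psi_n:B\otimes\CZ\to B$ with $\Psi_n(b\otimes1)\to b$. Every KMS state for $\gamma\otimes\id_\CZ$ is a product state. Hence
\begin{equation}\label{eq:Psi}
\sup_{\omega\in S(\gamma)}|\omega(\Psi_n(x))-(\omega\otimes\tau_\CZ)(x)|\to0\qquad(x\in B\otimes\CZ).
\end{equation}

In the next lemma, $\CX$ is one of two sets. It is either the set of u.c.p.\ maps $x:A\to B$, or the set of self-adjoint elements $x\in B$ with $\|x\|\le\pi$ and $\max_{|t|\le1}\|\gamma_t(x)-x\|<\eps$.

\begin{lemma}\label{glue}
For $j=1,\dots,m$ let $d_j(x,\omega)=\omega(P_j(x))+f_j(\omega)$, where $f_j\in\operatorname{Aff}(S(\gamma))$. Here $P_j(x)$ is a self-adjoint $*$-polynomial over $B$ in translates of $x$ or of its values, or an integral or uniform limit of such polynomials. Suppose that for each extremal $\omega$ there is $x\in\CX$ with $\max_jd_j(x,\omega)<0$. Then a single $x\in\CX$ has this property for all $\omega\in S(\gamma)$.
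\end{lemma}
\begin{proof}
The closure of $\{(d_j(x,\cdot))_j:x\in\CX\}$ in $C(S(\gamma))^m$ is convex. Indeed, given $x_1,x_2$, choose a positive contraction $e\in\CZ$ that is close in trace norm to a projection of prescribed trace in the weak closure. By \eqref{eq:Psi}, the elements $\Psi_n(x_1\otimes e+x_2\otimes(1-e))$ approximate the corresponding convex combination.

If the conclusion fails, there are therefore positive measures $\mu_j$ on $S(\gamma)$, not all zero, such that
\[
\sum_j\int d_j(x,\cdot)\,d\mu_j\ge0\qquad(x\in\CX).
\]
By Choquet's theorem we may assume that they are carried by the extremal states. By hypothesis, there are a finite Borel partition $(E_k)$ and elements $x_k\in\CX$ with $\sum_{j,k}\int_{E_k}d_j(x_k,\cdot)\,d\mu_j<0$.

Put $\mu=\sum\mu_j$. By \ref{dual}, the integral $\int\hat\omega\,d\mu$ is the central decomposition of a trace. So $B\rtimes\IR$ generates $\int^\oplus M_\omega\rtimes\IR\,d\mu$. Taking fixed points under $\theta$, we see that $B$ generates $\int^\oplus M_\omega\,d\mu$.

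We can thus approximate the central projections $1_{E_k}$ strongly by positive elements $e_k\in B$ with $\sum e_k^2=1$. After averaging the $e_k^2$ along the flow, the $e_k$ are almost invariant in norm. Then $x=\sum e_kx_ke_k$ lies in $\CX$ and violates the displayed inequality.
\end{proof}

A u.c.p.\ map $\sigma:A\to C$ has a u.c.p.\ lift $(\sigma_n)$. We say that $\sigma$ \emph{induces} a morphism $\kappa:S(\gamma)\to S(\alpha)$ if
\[
\sup_{\omega\in S(\gamma)}|\omega(\sigma_n(a))-\kappa(\omega)(a)|\to0\qquad(a\in A).
\]

We shall use the equicontinuous Ocneanu ultraproduct of flows with KMS states at bounded inverse temperatures; see \cite{MT}. If the tolerance in \ref{Wstar} tends to $0$ along the sequence, the identifications given there induce an isomorphism of these ultraproducts that preserves flows and states exactly.

\begin{theorem}\label{tracial}
Let $\alpha$ be a regular flow on $A$, and let $\kappa:S(\gamma)\to S(\alpha)$ be a morphism.
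\begin{enumerate}
\item[(i)] There is an equivariant u.c.p.\ map $\sigma:A\to C$ that induces $\kappa$ and is multiplicative modulo $J$.
\item[(ii)] If two unital equivariant $*$-homomorphisms $\varphi,\psi:A\to C$ induce $\kappa$, then there is a unitary $v\in C^\gamma$ with $\ad(v)\circ\varphi=\psi$ modulo $J$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Let $(\omega,\beta)\in S(\gamma)$ be extremal, and let $Z$ be the center of $M_{\kappa(\omega)}$. The fixed-point algebra of $\CR_\beta$ contains a diffuse abelian subalgebra, and $\CR_\beta\cong\CR_\beta\bar\otimes\CR_\beta$. So $Z\bar\otimes\CR_\beta$ embeds into $\CR_\beta$, preserving flows and states.

Combining this with \ref{Wstar} on both sides, we get a sequence of $*$-homomorphisms $A\to M_\omega$. In the ultrapower they are equivariant and pull $\omega$ back to $\kappa(\omega)$. By nuclearity we may approximate them $*$-strongly by u.c.p.\ maps $\sigma:A\to B$. So for given $T$ and finitely many $a$, the quantities
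\begin{gather*}
\omega\big(\sigma(a^*a)-\sigma(a)^*\sigma(a)\big),\qquad
\int_0^T\|\gamma_t\sigma(a)-\sigma\alpha_t(a)\|_\omega^2\,dt,\\
\pm\operatorname{Re}\big(\omega(\sigma(a))-\kappa(\omega)(a)\big)
\end{gather*}
can be made arbitrarily small. By \ref{glue}, one $\sigma$ achieves this for all $\omega$. The average $T^{-1}\int_0^T\gamma_{-t}\sigma\alpha_t\,dt$ has the same properties, and it is almost equivariant in norm. Let the data exhaust and $T\to\infty$.

(ii) Fix a finite set $F\subset A$ and $\eps>0$. By a diagonal argument, it suffices to find for all large $n$ a self-adjoint element $x\in\CX$ with
\[
\|e^{ix}\varphi_n(a)-\psi_n(a)e^{ix}\|_\omega^2<\eps\qquad(a\in F,\ \omega\in S(\gamma)).
\]
By \ref{glue} we may let $x$ depend on an extremal $\omega$. Suppose that this fails for $(\omega_n,\beta_n)$ along a subsequence. Let $\mathbf M$ be the equicontinuous ultraproduct of the $M_{\omega_n}$, identified with that of the $\CR_{\beta_n}$. Its state is $\beta$-KMS for $\beta=\lim\beta_n$. It has two further properties.
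\begin{itemize}
\item Its fixed-point algebra is a finite factor. Indeed, averaging an element over $m$ permutations of long blocks of tensor factors brings it within $O(m^{-1/2})$ of a scalar, and these permutations are invariant unitaries.
\item Given a separable subalgebra, there is an equivariant state-preserving embedding $\chi:\CR_\beta\to\mathbf M$ that commutes with it and is independent of it. It is obtained from distant tensor factors.
\end{itemize}

The maps $\varphi$ and $\psi$ pull the state of $\mathbf M$ back to the same $\beta$-KMS state $\omega'$. So they extend to normal embeddings of $M_{\omega'}$. Identify $M_{\omega'}=Z\bar\otimes\CR_\beta$ as in \ref{Wstar}, with a small tolerance. Approximate a given finite set, boundedly and $*$-strongly, inside $Z_0\otimes M_3^{\otimes k}$, where $Z_0\subset Z$ is finite-dimensional. By the first property, we may conjugate by an invariant unitary and assume that $\varphi=\psi$ on $Z_0$. Choose $\chi$ for the two ranges.

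Let $V\in M_{\omega'}\bar\otimes\CR_\beta$ exchange the first $k$ tensor factors of the two copies of $\CR_\beta$. Uniformly in $k$, it is almost invariant and almost commutes with $\omega'\otimes\omega_\beta$. The unitary
\[
(\psi\times\chi)(V)\,(\varphi\times\chi)(V)\in\mathbf M
\]
inherits these properties, and it conjugates $\varphi$ to $\psi$ on $Z_0\otimes M_3^{\otimes k}$.

A diagonal argument yields an invariant unitary in $\mathbf M$ conjugating $\varphi$ to $\psi$. Write it as $e^{ix}$ with $x$ invariant and $\|x\|\le\pi$. Lift $x$ to a sequence, approximate by Kaplansky's theorem, and average along the flow. This gives elements of $\CX$ that contradict the choice of the $\omega_n$.
\end{proof}

\section{Classification of lifts}

We keep $B$, $\gamma$, $C$ and $J$ as in Section 4. Let $\alpha$ be an outer flow on $A$ with simple crossed product. The first lemma replaces a family by a single element. It combines random matrices with a comparison argument in $\CZ$ from \cite{Ro}.

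\begin{lemma}\label{single}
Let $(x_i^k)_i$, for $k=1,\dots,m$, be families in $B$ with
\[
\Big\|\sum_ix_i^{k*}x_i^k\Big\|\le L^2,\qquad\Big\|\sum_ix_i^kx_i^{k*}\Big\|\le\eta^2,\qquad\eta>0 .
\]
Let $F\subset B$ be a compact set of contractions and $T>0$. Then there are $z_i\in\CZ$ such that the elements $X^k=\sum_ix_i^k\otimes z_i$ satisfy
\[
\Big\|X^{k*}b\,(\gamma_t\otimes\id)(X^l)-\sum_ix_i^{k*}b\gamma_t(x_i^l)\Big\|\le3\eta(L+\eta)\qquad(b\in F,\ |t|\le T).
\]
\end{lemma}
\begin{proof}
Take a circular system $c_{ij}=\ell_{ij}+\ell_{ij}'^*$, $j=1,2$, where the $\ell_{ij}$ and $\ell'_{ij}$ are isometries with orthogonal ranges. Consider the $1\times2$ matrices $\sum_ix_i^k\otimes(c_{i1},c_{i2})$. The terms $\ell_{ij}$ produce exactly $1_2\otimes\sum_ix_i^{k*}b\gamma_t(x_i^l)$. The terms $\ell'^*_{ij}$ have total norm at most $\sqrt2\eta$. So the estimate holds strictly for these matrices.

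By \cite{HT2}, a circular system is a strong limit of matrices. Since $B$ is nuclear, the estimate persists when $(c_{i1},c_{i2})$ is replaced by a suitable scalar matrix $G_i\in M_{n,2n}$.

Choose a positive element of $\CZ$ whose rank lies strictly between $1/2n$ and $1/n$. By strict comparison, there are a function $e$ of this element, an isometry $S\in M_{2n,1}(\CZ)$ with $(1\otimes e)S=S$, and $R\in M_{1,n}(\CZ)$ with $R^*R=1\otimes e$. Put $z_i=RG_iS$. Then $z_i^*z_j=S^*G_i^*G_jS$, and the estimate follows by compressing with $S$.
\end{proof}

Let $\sigma:A\to C$ be an equivariant u.c.p.\ map that is multiplicative modulo $J$. Call a separable invariant \cstar-subalgebra $J_0\subset J$ \emph{admissible} if $\sigma(A)J_0\subset J_0$ and $\sigma(ab)-\sigma(a)\sigma(b)\in J_0$ for all $a,b\in A$. Every separable subset of $J$ lies in an admissible subalgebra.

\begin{prop}\label{pack}
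Let $J_0$ be admissible, and let $(Y,V)$ be a correspondence for $A$ over $J_0$. Then there is a linear map $j:Y\to J$ such that
\[
j(y)^*j(y')=\langle y,y'\rangle,\quad j(ay)=\sigma(a)j(y),\quad j(V_ty)=\gamma_t(j(y)),\quad J_0\,j(Y)=0 .
\]
\end{prop}
\begin{proof}
The map $\sigma$ acts multiplicatively on $\{X\in C:J_0X=0\}$. By a diagonal argument, it therefore suffices to do the following. Given finitely many $y^k\in Y$, find $X^k\in C$ with $J_0X^k=0$ such that $X^{k*}\sigma(a)\gamma_t(X^l)$ approximates $\langle y^k,aV_ty^l\rangle$ on given compact sets of $a$ and $t$.

We first reduce to $Y=\CH\otimes J_0$ for a covariant representation $\CH$ of $A$. Let $f\in C_c(\IR)$ be a unit vector that is almost invariant under translations. By nuclearity, the $A$-coefficients of the vectors $V_{-r}y^k$, for $r\in\operatorname{supp}f$, are approximated by those of continuous paths $\zeta^k(r)\in\CH_0\otimes J_0$. Here $\CH_0$ is an ordinary representation of $A$. The functions $r\mapsto f(r)(1\otimes\gamma_r)\zeta^k(r)$ lie in $L^2(\IR,\CH_0)\otimes J_0$. For the regular representation, their coefficients approximate $\langle\lambda_tf,f\rangle\langle y^k,aV_ty^l\rangle$.

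So let $y^k=\sum_m\xi_m\otimes c^k_m$. Choose families $(r_{m,i})_i$ for the vectors $\xi_m$ as in \ref{matrix}. Quasicentral, almost invariant approximate units and a diagonal argument give a positive contraction $h\in J^\gamma$ that commutes with $\sigma(A)$ and acts as a unit on $J_0$. Represent $h$ by band-limited positive contractions $h_n$. By \ref{comparison}, there are families $w$ in $B((-1/n,1/n))$, depending on $n$, with
\[
\sum w^*w\to1,\qquad\sum w^*h_nw\to0,\qquad\sum wh_nw^*\to0 .
\]
Using representing sequences for $\sigma$ and the $c^k_m$, put
\[
x^k_{i,w}=(1-h_n)\sum_m\sigma_n(r_{m,i})\,w\,h_n\,c^k_{m,n}.
\]
Then $\sum x^kx^{k*}\to0$. Viewed as columns, $(1-h_n)w$ and $\gamma_t(w)$ are asymptotically equal to $w$. Also $1-h$ annihilates the multiplicative defects of $\sigma$. Hence $\sum x^{k*}\sigma_n(a)\gamma_t(x^l)$ asymptotically approximates the required coefficient, with an error determined by the choice of the $r_{m,i}$.

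Apply \ref{single} for each $n$, and move the result into $B$ by a sufficiently late map $\Psi_{n'}$. The resulting sequences $X^k$ retain the left factor $1-h$, so $J_0X^k=0$. Their coefficients show that they are almost equicontinuous, to the accuracy of the approximation. After the diagonal argument they lie in $C$.
\end{proof}

\begin{rem}\label{jstar}
The map $(c,y)\mapsto c+j(y)$ preserves inner products on $J_0\oplus Y$. It therefore induces an equivariant $*$-homomorphism $j_*:\mathbb K(J_0\oplus Y)\to J$ extending the inclusion of $J_0$. If $\pi$ denotes the action of $A$ on $Y$, then $j_*((\sigma(a)\oplus\pi(a))k)=\sigma(a)j_*(k)$.
\end{rem}

For the main result of this section, write $A=A_0\otimes A_1$ with a product flow. We allow $A_0=\IC$.

\begin{theorem}\label{lifts}
Suppose that $\sigma$ is multiplicative on $A_0$. Let $J_0$ be admissible, and suppose that the restriction map $KK_*(A,J_0)\to KK_*(A_0,J_0)$ is bijective.
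\begin{enumerate}
\item[(i)] There is a unital equivariant $*$-homomorphism $A\to C$ that agrees with $\sigma$ on $A_0$ and agrees with $\sigma$ modulo $J$.
\item[(ii)] Suppose that $\sigma$ and $\psi:A\to C$ are equivariant $*$-homomorphisms that agree on $A_0$, and that $(\sigma-\psi)(A)\subset J_0$. Then $\psi=\ad(v)\circ\sigma$ for a unitary $v\in C^\gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
By \ref{KKfacts}(i), the restriction map is also bijective on $KK^\IR_*$.

(ii) The maps $\sigma$ and $\psi$ form a Cuntz pair on the module $J_0$. Its restriction to $A_0$ is degenerate, so its class vanishes. Apply \ref{KKfacts}(iii), and compress by the common image of the unit of $A$. We obtain a correspondence $(Y,\pi)$ and unitaries $1+k_n\in1+\mathbb K(J_0\oplus Y)$ that are asymptotically invariant and asymptotically conjugate $\sigma\oplus\pi$ to $\psi\oplus\pi$.

Choose $j$ as in \ref{pack}. Since $J_0\,j(Y)=0$, the identity in \ref{jstar} holds for both $\sigma$ and $\psi$. Hence the unitaries $v_n=1+j_*(k_n)$ are asymptotically invariant, and
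\[
v_n\sigma(a)-\psi(a)v_n=j_*\big((1+k_n)(\sigma\oplus\pi)(a)-(\psi\oplus\pi)(a)(1+k_n)\big)\to0 .
\]
A diagonal argument gives $v$.

(i) The Stinespring module $A\otimes_\sigma J_0$ is a correspondence containing $J_0$ as an invariant summand. The projection $p$ onto this summand commutes with $A$ modulo compacts, and with $A_0$ exactly. So the resulting class in $KK^\IR_1(A,J_0)$ vanishes.

By \ref{KKfacts}(ii), we may add a degenerate cycle so that $p$ is homotopic to a degenerate projection $q$. The homotopy runs through projections modulo compacts that commute with the representation $\pi$ and the flow $V$ modulo compacts. Lift it to a unitary $W$ that commutes with $\pi$ and $V$ modulo compacts and has $W^*qW-p$ compact. Put
\[
\rho=W^*q\pi(\cdot)W,\qquad V'_t=W^*V_tW .
\]
We are then in the following situation.
\begin{enumerate}
\item[$(*)$] The module is an invariant direct sum $J_0\oplus Y\oplus Y_0$, where $(Y,\pi_Y)$ is a correspondence. The covariant pair $(\rho,V')$ differs by compacts from $(\sigma',V)$, where $\sigma'=\sigma\oplus\pi_Y\oplus0$.
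\end{enumerate}
This situation is preserved when we add a Cuntz pair for $A$.

On $A_0$, the pairs $(\rho,V')$ and $(\sigma',V)$ form a Cuntz pair. By surjectivity of restriction, we may add a Cuntz pair for $A$ so that its class becomes zero. Now apply \ref{KKfacts}(iii) to $A_0$. The unital part $Y'$ of the added covariant pair is only a correspondence for $A_0$. However, it is a direct summand of the correspondence $Y'\otimes\CH_1$ for $A$, where $\CH_1$ is the GNS space of an invariant state on $A_1$. Enlarge it in this way, and extend the unitaries $w_n$ by $1$.

So we have $(*)$, and the representations $\rho_n=\ad(w_n)\circ\rho$ are asymptotically equivariant for $V$ and converge to $\sigma'$ on $A_0$. After a small unitary correction, $\rho_n(1)=\sigma'(1)$. Thus $\rho_n$ is a unital representation on $J_0\oplus Y$. By \ref{jstar}, the formula
\[
\varphi^{(n)}(a)=\sigma(a)+j_*\big(\rho_n(a)-(\sigma\oplus\pi_Y)(a)\big)
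\]
defines unital $*$-homomorphisms $A\to C$. They agree with $\sigma$ modulo $J$, are asymptotically equivariant, and converge to $\sigma$ on $A_0$. A diagonal argument completes the proof.
\end{proof}

\section{Flows on strongly self-absorbing \cstar-algebras}

Let $\CD$ be a finite strongly self-absorbing \cstar-algebra. It is simple, nuclear and $\CZ$-stable, and it has a unique tracial state. By \cite{DW}, the first-factor embedding $\CD\to\CD\otimes\CD$ is a $KK$-equivalence. Consequently the unit induces an isomorphism $KK_*(\CD,J_0)\cong K_*(J_0)$ for every separable $\CD$-stable algebra $J_0$.

\begin{lemma}\label{Dstable}
Every regular flow $\gamma$ on $\CD$ is strongly cocycle conjugate to $\gamma\otimes\id_\CD$.
\end{lemma}
\begin{proof}
Take $B=\CD$. The tracial weak closures of $\CD$ and $\CZ$ are isomorphic. So there are u.c.p.\ maps $\CD\to\CZ$ that are asymptotically multiplicative in trace norm. Composing them with sufficiently late maps $\Psi_n(1\otimes\cdot)$ gives a u.c.p.\ map $\sigma_1:\CD\to(C\cap B')^\gamma$. By \eqref{eq:Psi}, it is multiplicative modulo $J$.

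Apply \ref{lifts}(i) with $A_0=B$, $A_1=\CD$, the flow $\gamma\otimes\id_\CD$, and $\sigma(b\otimes d)=b\sigma_1(d)$. We obtain a unital $*$-homomorphism $\CD\to(C\cap B')^\gamma$. The claim follows from \cite[3.7]{Sz1}.
\end{proof}

\begin{theorem}\label{EU}
Let $\alpha$ and $\gamma$ be regular flows on $\CD$. Every morphism $\kappa:S(\gamma)\to S(\alpha)$ is induced by a unital equivariant $*$-homomorphism $(\CD,\alpha)\to\CD_{\infty,\gamma}$. It is unique up to conjugation by an invariant unitary.
\end{theorem}
\begin{proof}
By \ref{Dstable}, every separable subset of $C$ commutes with a unital copy of $\CD$ in $C^\gamma$. Multiplying an admissible algebra $J_0$ by such a copy gives a larger admissible algebra isomorphic to $J_0\otimes\CD$. For this algebra, the hypothesis on restriction in \ref{lifts} holds with $A_0=\IC$. Now combine \ref{tracial} and \ref{lifts}.
\end{proof}

Next we construct the model flows. The method is that of \cite{BEK,EST}; we repeat it because we need control of the spectral subspaces.

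\begin{lemma}\label{periodic}
Let $(S,\pi)$ be a compact simplex bundle with one point over $0$, and let $p>0$. There is a flow $\alpha^{S,p}$ on $\CZ$ with KMS bundle $S$ that has, for each of the frequencies $\pm p$, a family $x$ of eigenoperators with $\sum x^*x=1$.
\end{lemma}
\begin{proof}
The state space $\Delta$ of $\operatorname{Aff}(S)$ is a metrizable Choquet simplex. The states satisfying $\omega(e^{-p\pi}f)=e^{-p\beta}\omega(f)$ for all $f$ are the evaluations at points of $\pi^{-1}(\beta)$; see \cite{BEK,EST}.

Map $\IZ[z^{\pm1}]$ to $\operatorname{Aff}(S)$ by $z^n\mapsto e^{-np\pi}$, and give it the induced strict order. Let $E$ be the unital classifiable \cstar-algebra with this $K_0$-group and pairing, with $K_1(E)=0$, and with trace simplex $\Delta$; see \cite{El}. By classification \cite{CGSTW}, $E\otimes\mathbb K$ has an automorphism inducing multiplication by $z$ on $K_0$ and by $e^{-p\pi}$ on $\operatorname{Aff}(S)$. After tensoring with the two-sided shift on $\CZ^{\otimes\IZ}$, all its non-zero powers are strongly outer.

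Cut the crossed product by $1_E$ and tensor with $\CZ$. The result is simple, nuclear and satisfies the UCT. It has a unique trace, because $S$ has one point over $0$. By the Pimsner--Voiculescu sequence it has the $K$-theory of $\IC$, with the unit as generator. So it is isomorphic to $\CZ$.

Let $\alpha^{S,p}$ be the dual action, run at speed $p$ and suitably oriented. Its $\beta$-KMS states correspond to the normalized traces on $E\otimes\mathbb K$ that are scaled by $e^{-p\beta}$. These form the bundle $S$. The families $x$ exist because the fixed-point algebra is simple and unital.
\end{proof}

A compact set $K\subset\IR$ containing $0$ is a bundle with one-point fibres. Define
\[
\gamma^K=\id_\CD\otimes\big(\alpha^{K,1}\otimes\alpha^{K,\sqrt2}\big)^{\otimes\infty},
\]
viewed as a flow on $\CD$.

\begin{lemma}\label{models}
For every flow $\alpha$ on $\CD$, the flow $\alpha\otimes\gamma^K$ is regular, and its KMS bundle is the part of $S(\alpha)$ over $K$.
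\end{lemma}
\begin{proof}
If $\omega$ is a $\beta$-KMS state on a tensor product and $a\ge0$, then $\omega(a\otimes\cdot)$ is a $\beta$-KMS functional. So $\omega$ is a product state whenever the second factor has only one $\beta$-KMS state. This gives the statement about the bundle. Condition (R1) is clear.

For $p\in\IZ+\sqrt2\IZ$, there is a family of eigenoperators of frequency $p$ with $\sum x^*x=1$, supported on finitely many tensor factors. Shifting it to infinity gives a central sequence of such families $x_n$. Their trace norms are constant, which implies (R2).

For $b=f(H)af(H)$ with $f\in C_c(\IR)$, we have
\[
\sum x_n^*bx_n=f(H+p)\Big(\sum x_n^*ax_n\Big)f(H+p)\to\theta_{-p}(b).
\]
So all ideals of the crossed product are $\theta$-invariant, which gives (R3). The sequence $\sum x_nx_n^*$ is bounded, invariant and central. Its weak cluster points in the GNS representation of an extremal trace $\tau'$ on the crossed product are therefore scalars. Applying $\tau'$ to the displayed formula shows that $\tau'\circ\theta_{-p}$ is a multiple of $\tau'$. These $p$ are dense in $\IR$, so (R4) holds.
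\end{proof}

We can now prove the theorem from the introduction.

\begin{theorem}\label{main}
The assignment $\alpha\mapsto S(\alpha)$ is a bijection from the strong cocycle conjugacy classes of regular flows on $\CD$ onto the isomorphism classes of compact simplex bundles with one point over $0$.
\end{theorem}
\begin{proof}
A cocycle conjugacy identifies the crossed products together with their dual flows. By \ref{dual} it identifies the cones of KMS functionals. If the cocycle is a limit of coboundaries, then the elements $f(H)$ for the two flows are approximately unitarily equivalent for $f\in C_c(\IR)_+$. Every lower semicontinuous trace then agrees on them, so KMS states correspond to KMS states. Thus the assignment is well-defined.

For surjectivity, apply \ref{models} to $\id_\CD\otimes\alpha^{S,1}$ and $K=\pi(S)$.

For injectivity, let $\kappa:S(\gamma)\to S(\alpha)$ be an isomorphism. Let $(\sigma_n)$ represent the map given by \ref{EU}. All its subsequences induce $\kappa$, so any two of them are conjugate by an invariant unitary. After passing to a subsequence, we thus find unitaries $v_n$ with $\max_{|t|\le1}\|\gamma_t(v_n)-v_n\|<2^{-n}$, such that $\ad(v_n)\circ\sigma_{n+1}$ is within $2^{-n}$ of $\sigma_n$ on the first $n$ terms of a dense sequence.

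Put $w_n=v_1\cdots v_{n-1}$. Then $\ad(w_n)\circ\sigma_n$ converges to a unital $*$-homomorphism $\varphi$, and $w_n\gamma_t(w_n^*)$ converges locally uniformly to a cocycle $u_t$. They satisfy
\[
\ad(u_t)\circ\gamma_t\circ\varphi=\varphi\circ\alpha_t .
\]
In the same way, $\kappa^{-1}$ gives a cocycle morphism $(\psi,u')$ and unitaries $w_n'$.

The composition $\psi\varphi$ has the cocycle $\psi(u_t)u'_t$. Let $y_n=w'^*_{l(n)}\psi(w_n^*)$, where $l(n)$ grows sufficiently fast. Then $y_n\psi(u_t)u_t'\alpha_t(y_n^*)\to1$. Moreover, the maps $\ad(y_n)\circ\psi\varphi$ define an equivariant $*$-homomorphism into $\CD_{\infty,\alpha}$ that induces the identity on $S(\alpha)$. By \ref{EU}, it is conjugate to the constant embedding by an invariant unitary.

So the composition is approximately unitarily equivalent to the identity as a cocycle morphism, and the same holds in the other order. By the Elliott intertwining theorem for cocycle morphisms \cite[Section 4]{SzC}, $(\varphi,u)$ is approximately unitarily equivalent to a cocycle conjugacy. Its cocycle is again a limit of coboundaries.
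\end{proof}

\begin{theorem}\label{ssa}
Let $\alpha$ be a regular flow on $\CD$, and let $K$ be the set of inverse temperatures of its KMS states. The following are equivalent:
\begin{enumerate}
\item[(i)] $\alpha$ is semi-strongly self-absorbing;
\item[(ii)] $\alpha$ has exactly one $\beta$-KMS state for each $\beta\in K$;
\item[(iii)] $\alpha$ is very strongly cocycle conjugate to $\gamma^K$.
\end{enumerate}
The flows $\gamma^K$ are pairwise not cocycle conjugate, and $\gamma^K\otimes\gamma^L$ is very strongly cocycle conjugate to $\gamma^{K\cap L}$.
\end{theorem}
\begin{proof}
The flows $\gamma^K$ and $\gamma^K\otimes\gamma^K$ are regular, and both have KMS bundle $K$. The two factor embeddings induce the same morphism. So by \ref{EU}, $\gamma^K$ has approximately $\IR$-inner half-flip. It is also conjugate to its infinite tensor power. Hence it is semi-strongly self-absorbing by \cite[4.6]{Sz1}, which proves (iii)$\Rightarrow$(i).

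(i)$\Rightarrow$(ii): Let $\omega_1,\omega_2$ be $\beta$-KMS states. By the KMS condition, $\omega_1\otimes\omega_2$ is asymptotically invariant under conjugation by asymptotically invariant unitaries. Applying this to the half-flip gives $\omega_1=\omega_2$.

(ii)$\Rightarrow$(iii): By \ref{main}, $\alpha$ is strongly cocycle conjugate to $\gamma^K$. So the two flows are semi-strongly self-absorbing and absorb each other. They are unitarily regular by (R1) and \cite[5.3]{Sz3}. By \cite[2.2]{Sz3}, both are very strongly cocycle conjugate to $\alpha\otimes\gamma^K$.

The set $K$ is invariant under cocycle conjugacy by \ref{dual}. The last statement follows from \ref{models} and (ii)$\Rightarrow$(iii).
\end{proof}

\begin{rem}
Condition (R3) rules out ground states. Approximately inner flows are therefore covered only after tensoring with some $\gamma^K$. Without (R4), one expects the KMS bundle to be replaced by the dual flow on the whole trace cone of the crossed product. We do not know whether (R1) follows from the other three conditions.
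\end{rem}

\end{document}
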